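\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\partial\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A negatively pinched domain]{A negatively pinched strictly pseudoconvex domain without nonconstant bounded holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq3$ we construct a contractible strictly pseudoconvex domain in $\C^n$ with smooth boundary which carries a complete K\"ahler metric with sectional curvature between two negative constants, and on which every bounded holomorphic function is constant. Thus Yau's question on bounded holomorphic functions has a negative answer even under two-sided curvature bounds. In $\C^2$ the construction gives a contractible, hyperconvex, Kobayashi and Bergman complete strictly pseudoconvex domain with the same Liouville property.
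\end{abstract}
\maketitle

It is an old problem to find intrinsic conditions which force a complex manifold $X$ to have nonconstant bounded holomorphic functions. Natural candidates are the properties enjoyed by good bounded domains, and the relations among them are well understood. Bounded hyperconvex domains are Bergman complete by the work of B\l ocki--Pflug \cite{BP} and Herbort \cite{Her}, and Chen \cite{Chen} extended this to hyperconvex manifolds. Sibony \cite{Sib81} showed that a bounded smooth strictly plurisubharmonic function on $X$ makes $X$ Kobayashi hyperbolic.

Completeness of the invariant metrics is not enough. Shcherbina and Zhang \cite{SZ} found a strictly pseudoconvex domain in $\C^2$ with smooth boundary which is Kobayashi and Bergman complete, although all its bounded holomorphic functions are constant. Their domain surrounds a Wermer type set on which every bounded continuous plurisubharmonic function is constant. Hence it is not hyperconvex, and its core (the set where no smooth plurisubharmonic function bounded from above is strictly plurisubharmonic, see \cite{HST}) is nonempty.

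A much stronger hypothesis is that $X$ is simply connected and has a complete K\"ahler metric which is \emph{negatively pinched}, that is, whose real sectional curvature lies between two negative constants. By results of Greene--Wu \cite{GW} and Wu--Yau \cite{WY}, the Bergman, Kobayashi--Royden and K\"ahler--Einstein metrics of $X$ are then uniformly equivalent to the given metric. A question going back to Wu \cite[p.~195]{Wu} asks whether such an $X$ is biholomorphic to a bounded domain, and Yau \cite[Problem 38]{Yau} asked for nonconstant bounded holomorphic functions on $X$. Both questions have also been posed without the lower curvature bound, see \cite[p.~103]{WY}.

Two recent preprints of OpenAI are the closest to our work. In \cite{O1} a contractible negatively pinched domain in $\C^3$ is constructed which is not biholomorphic to a bounded domain. It is a Hartogs domain over the ball, so it has many bounded holomorphic functions. In \cite{O2}, for some sufficiently large dimension, a contractible domain without nonconstant bounded holomorphic functions is given a complete K\"ahler metric of sectional curvature at most $-1$. This curvature is unbounded below and, as \cite{O2} points out, the example does not decide the negatively pinched case.

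Here we decide that case in every dimension $n\geq 3$, and we do so within the class of domains considered in \cite{SZ}.

\medskip\noindent
{\bf Main Theorem.} {\em For every $n\geq2$ there is an unbounded strictly pseudoconvex domain $\Omega\subset\C^n$ with $\mathcal C^\infty$ boundary such that:
\begin{enumerate}
\item $\Omega$ is diffeomorphic to $\R^{2n}$.
\item $\Omega$ has a smooth bounded strictly plurisubharmonic exhaustion function. In particular, it is hyperconvex and its core is empty.
\item The Bergman metric of $\Omega$ exists and is complete.
\item The Kobayashi pseudodistance of $\Omega$ is a complete distance.
\item If $n\geq3$, then $\Omega$ carries a complete K\"ahler metric whose real sectional curvature lies between two negative constants. The Bergman, Kobayashi--Royden and complete K\"ahler--Einstein metrics are uniformly equivalent to it.
\item Every bounded holomorphic function on $\Omega$ is constant.
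\end{enumerate}}

\medskip
Property (2) is the opposite of what happens in \cite{SZ}. It shows that, already in $\C^2$, the Liouville property (6) need not come from the core. We do not know whether (5) can also be achieved for $n=2$.

We obtain $\Omega$ from the Siegel half-space by stretching it along a sequence of complex tangent lines which go to infinity. Each stretched piece is part of a Hartogs domain. Its weight is chosen so that Cauchy's inequality makes one prescribed derivative of every bounded holomorphic function small, while for $n\geq3$ the curvature bounds do not depend on how small.

Several ingredients are taken from earlier work. Sums of regularized logarithms of peak functions at geometrically separated scales are used in \cite{O1}, where the peaks follow \cite{RW}. Our metric is of Calabi type \cite{Cal,HS}, and for a two-dimensional base Case 2 of our curvature estimate is essentially the Hartogs metric transfer proposition of \cite{O1}. Cauchy's inequality on long discs of varying slope appears in \cite{O2}. For $n=2$ we use logarithmic poles of small mass, as in \cite{Sib75}. There are two new steps. The first is a contraction inequality (Claim \ref{contraction}), which controls all holomorphic functions dominated by the weight, whereas the averaging argument of \cite{O1} excludes only the zero-free ones. The second is a localization which leaves the Siegel half-space and its metric unchanged outside a thin cylinder, so that infinitely many pieces can be combined. No result of \cite{O1} or \cite{O2} is assumed below.

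\section{Construction of special weights}\label{weights}

Put $m=n-1$ and write the points of $\C^m$ as $\zeta=(z,t)\in\C^{m-1}\times\C$. We regard $\dd u$ and $|\partial u|^2$ as the Hermitian forms $(u_{i\bar j})$ and $(u_iu_{\bar j})$. Set
\[
y:=\Im t-|z|^2,\qquad \HH:=\{y>0\},\qquad \varphi_0:=-\log y,\qquad g_0:=\dd\varphi_0 .
\]
Then $(\HH,g_0)$ is the complex hyperbolic space. The \emph{translations} and \emph{dilations}
\[
T_{b,s}(z,t):=(z+b,\ t+s+2i\langle z,b\rangle+i|b|^2),\qquad D_\rho(z,t):=(\rho z,\rho^2t),
\]
where $b\in\C^{m-1}$, $s\in\R$, $\rho>0$ and $\langle z,b\rangle=\sum z_k\bar b_k$, are isometries of $g_0$. We have $y\circ T_{b,s}=y$ and $y\circ D_\rho=\rho^2y$, and dilations normalize the group of translations. For $p\in\HH$ let $\sigma_p$ be the unique map of the form $T_{b,s}\circ D_{\sqrt{y(p)}}$ which sends $o:=(0,i)$ to $p$.

For a smooth function $u$, let $[u]_p$ be the largest modulus of the real partial derivatives of $u\circ\sigma_p$ at $o$ of orders $1,2,3,4$. For a $(1,1)$-form $P$, let $\|P\|_p$ be the value of $|P|+|\nabla P|+|\nabla^2P|$ at $p$, where the norms and the connection are those of $g_0$. Then
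\[
\|\dd u\|_p\leq C[u]_p\qquad\text{and}\qquad [u\circ D_\rho]_p=[u]_{D_\rho p}.
\]

\begin{definition}
A weight is a real function $\beta\in\mathcal C_c^\infty(\{|\zeta|<4\})$ such that, on $\HH$, $\beta\leq0$ and $\varphi_0+\beta$ is strictly plurisubharmonic.
\end{definition}

We need a sequence of weights $\{\beta_N\}$ with the following property.

\medskip
{\bf Property $(\mathcal V)$:} {\sl For every $p\in\HH$,
\[
\lim_{N\to\infty}\ \sup\big\{|h(p)|:\ h\in\mathcal O(\HH),\ |h|^2\leq e^{\varphi_0+\beta_N}\big\}=0 .
\]}

\begin{proposition}\label{prop:weights}
For every $m\geq1$ there is a sequence of weights with Property $(\mathcal V)$.

If $m\geq2$, there is moreover a constant $\Lambda=\Lambda(m)\geq2$ for which the following holds. Given $A\geq1$ and $\eta>0$, one can choose this sequence $\{\beta_N\}$ and real functions $\alpha_N\in\mathcal C_c^\infty(\{|\zeta|<4\})$ so that, for every $N$ and every $p\in\HH$, the forms
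\[
\gamma:=\dd(\varphi_0+\beta_N),\qquad g:=\dd(\varphi_0+\alpha_N)
\]
satisfy at least one of the conditions
\begin{itemize}
\item[(I)] $\|\gamma-g_0\|_p+\|g-A_pg_0\|_p\leq\eta$ for some number $A_p\in[1,A]$;
\item[(II)] $g=Ag_0$ near $p$, $\gamma\geq\Lambda^{-1}g_0$ at $p$, and $\|\gamma\|_p\leq\Lambda$.
\end{itemize}
\end{proposition}

The rest of this section is the proof of this proposition. All functions $h$ in Property $(\mathcal V)$ satisfy $|h|^2\leq1/y$. By Montel's theorem, $(\mathcal V)$ therefore holds if every locally uniform limit of such functions, with $N\to\infty$, vanishes identically.

\medskip\noindent
{\bf Case 1.} {\it $m=1$.}

\smallskip
Take distinct points $t_1,t_2,\dots$ in $\{|t-i|<1/8\}$ and a smooth function $0\leq\chi\leq1$ which is supported in $\{|t-i|<1/2\}$ and equals $1$ on $\{|t-i|\leq1/4\}$. For $\varepsilon_N>0$ and $0<\delta_N<1/2$ the function
\[
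\beta_N:=\varepsilon_N\,\chi\sum_{j=1}^N\log\big(|t-t_j|^2+\delta_N\big)
\]
is nonpositive, and it is subharmonic on $\{|t-i|<1/4\}$. Elsewhere its second derivatives are bounded by $CN\varepsilon_N$, independently of $\delta_N$. Fix $\varepsilon_N$ so small that $\beta_N$ is a weight, and then $\delta_N$ so small that $\beta_N(t_j)\leq-N$ for $j\leq N$. Every limit function vanishes at all the points $t_j$, hence identically.

\medskip\noindent
{\bf Case 2.} {\it $m\geq2$.}

\smallskip
We start with a single scale. For $\nu\in\C^{m-1}$ put $E_\nu(z,t):=\exp(it+2\langle z,\nu\rangle-|\nu|^2)$. Direct substitution gives
\begin{equation}\label{E}
|E_\nu|=e^{-y-|z-\nu|^2},\qquad E_\nu\circ T_{b,s}=e^{i(s+2\Im\langle b,\nu\rangle)}E_{\nu-b}.
\end{equation}
For $\varepsilon>0$, to be fixed shortly, define
\[
U(x):=\varepsilon\log\frac{|1-2x|^2+e^{-1/\varepsilon}}{1+e^{-1/\varepsilon}}\quad(x\in\C),\qquad
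\psi:=\sum_{\nu\in(\mathbb Z+i\mathbb Z)^{m-1}}U(E_\nu).
\]
The function $U$ is smooth and subharmonic, $U(0)=0$, $U(x)\leq4\varepsilon|x|$ and $U(1/2)\leq-1$. By the Gaussian decay in \eqref{E}, $\psi$ is smooth and plurisubharmonic on $\C^m$. With a constant $C_0$ depending only on $m$, we have on $\overline\HH$
\begin{equation}\label{upper}
\psi\leq C_0\varepsilon e^{-y},\qquad\text{and}\qquad \psi\leq C_0\varepsilon-1\ \text{ where $E_\nu=\tfrac12$ for a lattice point $\nu$.}
\end{equation}
On $\overline\HH$, the derivatives of orders $0,\dots,4$ of $U(E_\nu)\circ T_{b,s}$ are bounded by a constant times $(1+|\nu-b|)^4|E_{\nu-b}|$. Summing over $\nu$, we get for every translation $T$
\begin{equation}\label{der}
|\partial^\mu(\psi\circ T)|\leq C(\varepsilon,R)\,e^{-y}\quad\text{on }\overline\HH\cap\{|z|\leq R\},\qquad |\mu|\leq4 .
\end{equation}
In particular, writing $y=y(p)$,
\begin{equation}\label{der2}
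|\psi(p)|\leq C(\varepsilon)e^{-y},\qquad [\psi]_p\leq C(\varepsilon)\sqrt y\,e^{-y/2}.
\end{equation}

Next we fix the constants. Let
\[
K_0:=\{|z|\leq\sqrt m,\ 0\leq\Re t\leq2\pi,\ y=\log2\},
\]
and let $G$ be the intersection of $\{y>1/2\}$ with an open ball containing $K_0$ and $o$. This is a convex domain. By Montel's theorem and the maximum principle there is $\theta=\theta(m)\in(0,1)$ such that
\begin{equation}\label{schwarz}
u\in\mathcal O(G),\quad |u|\leq1,\quad \min_{K_0}|u|^2\leq e^{-1}\quad\Longrightarrow\quad|u(o)|\leq\theta .
\end{equation}
Fix $\varepsilon$ with $C_0\varepsilon\leq\min\{1,\frac12\log\frac1\theta\}$.

For $q\in\HH$ consider the complex $(m-1)$-dimensional ball
\[
\Gamma(q):=\sigma_q\big(\{(z,i):|z|\leq1\}\big)
\]
centered at $q$. In this parametrization $y=y(q)(1-|z|^2)$ on $\Gamma(q)$. Also $T\Gamma(q)=\Gamma(Tq)$ for translations $T$. Choose $R$ so that the convex set $K:=\overline\HH\cap\{|\zeta|\leq R\}$ contains $\Gamma(q)$ for all $q\in G$.

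For $\lambda\geq3$ and $j\in\mathbb Z$ put $\psi_j:=\psi\circ D_{\lambda^j}$. If $T$ is a translation, then $\psi_j\circ T=\psi\circ T'\circ D_{\lambda^j}$ for another translation $T'$. For $j<0$ the set $D_{\lambda^j}K\subset K$ has diameter at most $2R\lambda^j$. So \eqref{der} gives
\begin{equation}\label{osc}
\sum_{j<0}\operatorname*{osc}_{T(K)}\psi_j\leq C_1/\lambda ,
\end{equation}
with $C_1$ independent of $T$ and $\lambda$. Fix $\lambda\geq3$ with $C_1/\lambda\leq\frac12\log\frac1\theta$, and then $c\in(0,\frac12]$ with
\begin{equation}\label{c}
\theta\lambda^{2c}<1 .
\end{equation}
The numbers $\varepsilon,\lambda,c$ depend only on $m$, and so do the constants $C$ in the rest of this section.

\begin{claim}\label{contraction}
Let $h\in\mathcal O(\HH)$ and $k_0\in\mathbb Z$, and for $k\geq k_0$ put
\[
W_k:=|h|^2\exp\Big(-\sum_{k_0\leq j<k}\psi_j\Big).
\]
If $y(p)=\lambda^{-2k}$, then there is $p'\in\sigma_p(K)$ with $y(p')=\lambda^{-2k-2}$ and $W_k(p)\leq\theta\,W_{k+1}(p')$.
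\end{claim}

\begin{proof}
After a dilation and a shift of indices we may assume that $k=0$, so that $\sigma_p=T=T_{b,s}$ is a translation. Put $v:=\sum_{k_0\leq j<0}\psi_j$, and let $p'$ be a maximum point of $W_1$ on $T(K)\cap\{y=\lambda^{-2}\}$.

For $q\in T(G)$, the set $\Gamma(q)\cap\{y\geq\lambda^{-2}\}$ is a ball of dimension $m-1\geq1$ centered at $q$, and its boundary lies in $T(K)\cap\{y=\lambda^{-2}\}$. The maximum principle on this ball and \eqref{osc} give
\[
|h(q)|^2\leq W_1(p')\exp\Big(v(p)+C_1/\lambda+\max_{\Gamma(q)}\psi\Big).
\]
By \eqref{upper} it follows that $|h|^2\leq M:=W_1(p')\exp(v(p)+C_1/\lambda+C_0\varepsilon)$ on $T(G)$.

Now take a lattice point $\nu$ with $|\nu-b|\leq\sqrt m$. By \eqref{E} there is a point $q\in T(K_0)$ with $z$-coordinate $\nu$ at which $E_\nu(q)=1/2$. Again by \eqref{E}, $E_\nu\circ\sigma_q$ depends on $t$ only, so $E_\nu=1/2$ on the whole of $\Gamma(q)$. The second part of \eqref{upper} therefore yields $|h(q)|^2\leq M/e$. From \eqref{schwarz} and the choice of $\varepsilon$ and $\lambda$ we conclude that
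\[
|h(p)|^2\leq\theta^2M\leq\theta\,W_1(p')\,e^{v(p)} .\qedhere
\]
\end{proof}

We now add up many scales and cut off. Fix a smooth function $\Theta:\R\to[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Fix smooth functions $\chi_1,\chi_2:\C^m\to[0,1]$ such that $\chi_i=1$ on $\{|\zeta|\leq i+1\}$ and $\operatorname{supp}\chi_i\subset\{|\zeta|<i+2\}$. Let $L$ be a large number, which will depend on $m,A,\eta$ but not on $N$, and let $k_0$ be an integer with $2k_0\log\lambda\geq5L$. For $N>k_0$ put
\[
\ell:=2N\log\lambda+L,\qquad V:=\sum_{k_0\leq j<N}\psi_j,
\]
\[
I(s):=\int_0^s\Theta\Big(\frac xL-2\Big)\Theta\Big(\frac{\ell-x}L\Big)dx,\qquad
J(s):=\int_0^s\Theta\Big(\frac xL-1\Big)\Theta\Big(\frac{\ell-x}L+1\Big)dx .
\]
Thus $I'$ equals $1$ on $[3L,\ell-L]$ and vanishes outside $(2L,\ell)$, while $J'$ equals $1$ on $[2L,\ell]$ and vanishes outside $(L,\ell+L)$. The derivatives of $I$ and $J$ of orders $2,3,4$ are bounded by $C/L$. Define
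\begin{align*}
\beta_N&:=\chi_1\cdot\big(\Theta(\varphi_0/L-3)\,V-(1-c)\,I(\varphi_0)\big),\\
\alpha_N&:=(A-1)\,\chi_2\,J(\varphi_0).
\end{align*}
For small $y>0$ these functions have the form $\chi_1\cdot(V-\mathrm{const})$ and $\mathrm{const}\cdot\chi_2$. The same formulas extend them to elements of $\mathcal C_c^\infty(\{|\zeta|<4\})$.

\begin{claim}
If $L$ is large, then every $\beta_N$ is a weight, and {\rm(I)} or {\rm(II)} holds at each point of $\HH$, with $\Lambda$ depending only on $m$.
\end{claim}

\begin{proof}
Clearly $\beta_N\leq0$ where $\varphi_0\leq3L$. At a point where $\varphi_0\geq3L$ put $s:=\min\{\varphi_0,\ell-L\}$. By \eqref{upper}, $V\leq\sum_{k_0\leq j<N}\exp(-\lambda^{2j}y)$. The indices with $\lambda^{2j}y\leq1$ satisfy $5L\leq2j\log\lambda\leq s$, and the remaining terms add up to at most $1$. Hence $V\leq2+(s-3L)/2$. On the other hand, $I(\varphi_0)\geq L\int_0^1\Theta+s-3L$. So $\beta_N\leq0$ for large $L$.

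Summing \eqref{der2} over the scales, we find that $[V]_p\leq C$ everywhere and that $|V|\leq C(1+\varphi_0)$ where $\varphi_0\geq0$. Moreover,
\begin{equation}\label{ends}
|V(p)|+[V]_p\leq C/L\ \text{ if }\varphi_0(p)\leq4L,\qquad [V]_p\leq C/L\ \text{ if }\varphi_0(p)\geq\ell ,
\end{equation}
because $\lambda^{2k_0}y\geq e^L$ in the first case and $\lambda^{2N}y\leq e^{-L}$ in the second.

Where $\varphi_0<L$ we have $\alpha_N=\beta_N=0$, and (I) holds. Let $\varphi_0(p)\geq L$. Then $[\chi_i]_p\leq C\sqrt{y(p)}$. We expand the derivatives of $\beta_N\circ\sigma_p$ and $\alpha_N\circ\sigma_p$ by the product and chain rules. Apart from the factor $A-1$, a term in which $\chi_i$ is differentiated is at most $C(1+\varphi_0)e^{-\varphi_0/2}\leq C/L$. The same bound $C/L$ holds for terms containing a derivative of $I$ or $J$ of order at least two and, by \eqref{ends}, for terms in which $\Theta(\varphi_0/L-3)$ is differentiated. Consequently,
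\begin{align*}
\gamma&=\big(1-(1-c)\chi_1I'(\varphi_0)\big)\,g_0+\chi_1\Theta(\varphi_0/L-3)\,\dd V+P_1,&\|P_1\|_p&\leq C/L,\\
g&=\big(1+(A-1)\chi_2J'(\varphi_0)\big)\,g_0+P_2,&\|P_2\|_p&\leq CA/L,
\end{align*}
where all scalar coefficients are frozen at $p$.

Since $V$ is plurisubharmonic, for large $L$ we get $\gamma\geq\frac c2g_0$ and $\|\gamma\|_p\leq C$. This defines $\Lambda$. If $|p|<3$ and $2L<\varphi_0(p)<\ell$, then $g=Ag_0$ near $p$, so (II) holds. If $|p|\geq3$ or $\varphi_0(p)\leq2L$, then $[\beta_N]_p=0$. If $\varphi_0(p)\geq\ell$, then $\|\gamma-g_0\|_p\leq C/L$ by \eqref{ends}. In these last cases (I) holds as soon as $L$ is large compared with $A/\eta$.
\end{proof}

It remains to check Property $(\mathcal V)$. The set $\Sigma:=\{|\zeta|<1,\ y=\lambda^{-2k_0}\}$ is a piece of a real hypersurface which does not depend on $N$. Let $|h|^2\leq e^{\varphi_0+\beta_N}$ and $p_{k_0}\in\Sigma$. Repeated use of Claim \ref{contraction} gives points $p_{k+1}\in\sigma_{p_k}(K)$ with $y(p_k)=\lambda^{-2k}$ and
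\[
|h(p_{k_0})|^2=W_{k_0}(p_{k_0})\leq\theta^{N-k_0}W_N(p_N).
\]
As long as $|p_k|\leq2$ we have $|p_{k+1}-p_k|\leq C\lambda^{-k}$. So, for large $L$, all these points lie in $\{|\zeta|\leq2\}$. At $p_N$ we have $\varphi_0=\ell-L\geq4L$, and therefore
\[
\varphi_0+\beta_N=\varphi_0+V-(1-c)I(\varphi_0)\leq V+c\varphi_0+3L .
\]
This gives $W_N(p_N)\leq e^{3L}\lambda^{2cN}$, whence
\[
\sup_\Sigma|h|^2\leq e^{3L}\theta^{-k_0}(\theta\lambda^{2c})^N .
\]
By \eqref{c}, every limit function vanishes on $\Sigma$, and thus on $\HH$. Proposition \ref{prop:weights} is proved.

\section{Construction of the domain $\Omega$}\label{domain}

Write the points of $\C^n$ as $(\zeta,w)$, and let
\[
r_0:=y-|w|^2,\qquad S:=\{r_0>0\},\qquad\mathcal Z:=\{|\zeta|\leq4\}\times\C .
\]
The Siegel half-space $S$ is biholomorphic to the unit ball. For a weight $\beta$ put $\varphi:=\varphi_0+\beta$, $r_\beta:=y-|w|^2e^\beta$ and
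\[
\Omega_\beta:=\{r_\beta>0\}=\{(\zeta,w)\in\HH\times\C:\ |w|^2e^{\varphi(\zeta)}<1\}.
\]
This domain contains $S$ and coincides with $S$ outside $\mathcal Z$. The set $\overline\Omega_\beta\cap\mathcal Z$ is compact.

The boundary of $\Omega_\beta$ is smooth and strictly pseudoconvex. Indeed, at a boundary point with $w\neq0$ we can use the defining function $\log|w|^2+\varphi$, and the complex tangent space projects isomorphically onto $\C^m$. At a boundary point with $w=0$ we have $dr_\beta=dy\neq0$, and the Levi form of $-r_\beta$ is $|dz|^2+e^\beta|dw|^2$, which is positive on $\{\partial y=0\}$.

We have $-\log r_\beta=\varphi_0+\varphi_1$, where $\varphi_1:=-\log(1-|w|^2e^\varphi)$. Both summands have the form $-\log(-u)$ with $u$ negative and plurisubharmonic. Hence
\begin{equation}\label{self}
\dd\varphi_i\geq|\partial\varphi_i|^2\quad(i=0,1),\qquad\dd(-\log r_\beta)\geq\tfrac12|\partial\log r_\beta|^2 .
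\end{equation}
Also $-\log r_\beta$ is strictly plurisubharmonic, since $\varphi_0$ is so in $\zeta$ and $\varphi_1$ is so in $w$.

Take a sequence $\{\beta_N\}$ from Proposition \ref{prop:weights}. If $n\geq3$, we use the numbers $A$ and $\eta$ given by Proposition \ref{prop:curv} below, which depend only on $m$ and $\Lambda$. Put $z_m:=w$, and define the translations and dilations of $S$ as in Section \ref{weights}, with $(z_1,\dots,z_m)$ in place of $z$. We will use the vector fields and the function
\[
Z_k:=\frac\partial{\partial z_k}+2i\bar z_k\frac\partial{\partial t}\quad(1\leq k\leq m),\qquad\Phi_1:=\frac14\log\frac{|t+i|^2}{r_0}\quad\text{on }S .
\]

Choose points $p_j\in S$ and indices $k_j\in\{1,\dots,m\}$ such that $\{p_j:k_j=k\}$ is dense in $S$ for each $k$. Let $b_j$ be the $(z_1,\dots,z_m)$-component of $p_j$, and let $\Pi_j$ interchange $z_{k_j}$ and $z_m$. For $s_j\in\R$ and $0<\rho_j\leq1/j$ consider the affine automorphism
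\[
F_j:=T_{b_j,s_j}\circ\Pi_j\circ D_{\rho_j}
\]
of $S$. Then $p_j=F_j(\zeta_j,0)$ for some $\zeta_j\in\HH$, and for holomorphic $f$
\begin{equation}\label{Z}
\frac{\partial(f\circ F_j)}{\partial w}(\zeta_j,0)=\rho_j\,(Z_{k_j}f)(p_j).
\end{equation}
We choose $s_j$, $\rho_j$ and an index $N_j$ inductively, and put
\[
\Omega_j:=F_j(\Omega_{\beta_{N_j}}),\qquad X_j:=\overline\Omega_j\cap F_j(\mathcal Z).
\]
The $j$-th step consists of four choices.

\smallskip
(a) Take radii $R_j'>R_j\geq j$, with $R_j>R'_{j-1}$ if $j>1$, such that $X_1,\dots,X_{j-1}\subset\{|\cdot|<R_j\}$ and the Kobayashi distance in $S$ between $S\cap\{|\cdot|\leq R_j\}$ and $S\cap\{|\cdot|\geq R_j'\}$ is at least $3$. This is possible because $t$ maps $S$ to the upper half-plane and $|t|\to\infty$ at infinity in $S$.

\smallskip
(b) Take $s_j$ so large that $T_{b_j,s_j}(\{|t|\leq4\})$ misses $\{|\cdot|\leq R_j'\}$. This set contains $F_j(\mathcal Z)$ for every $\rho_j\leq1$.

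\smallskip
(c) Take $\rho_j$ so small that $-\frac13\log r_0>\Phi_1+1$ on $F_j(S\cap\mathcal Z)$. This is possible because there $r_0\leq4\rho_j^2$, while $|t|$ is bounded independently of $\rho_j$.

\smallskip
(d) Using Property $(\mathcal V)$, take $N_j$ so large that $|h(\zeta_j)|\leq\rho_j/j$ for all $h\in\mathcal O(\HH)$ with $|h|^2\leq\exp(\varphi_0+\beta_{N_j})$.

\smallskip
Finally we define
\[
\Omega:=\bigcup_{j\geq1}\Omega_j .
\]
This is a domain containing $S$. By (a) and (b), the compact sets $X_j$ are disjoint and form a locally finite family, and $\Omega_j\setminus X_j=S\setminus X_j$. Hence the open sets $O_j:=\C^n\setminus\bigcup_{i\neq j}X_i$ cover $\C^n$, and
\[
\Omega\cap O_j=\Omega_j\cap O_j .
\]
In particular, $\partial\Omega$ is smooth and strictly pseudoconvex.

The functions $\rho_j^2\,r_{\beta_{N_j}}\circ F_j^{-1}$ on $\Omega\cap O_j$ fit together to a smooth function $r>0$ on $\Omega$. It equals $r_0$ outside $\bigcup X_j$, and $r\leq4/j^2$ on $\Omega\cap X_j$. By \eqref{self},
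\begin{equation}\label{selfr}
\dd(-\log r)>0,\qquad\dd(-\log r)\geq\tfrac12|\partial\log r|^2\qquad\text{on }\Omega .
\end{equation}
In the same way the maps $(\zeta,w)\mapsto(\zeta,we^{\beta_{N_j}(\zeta)/2})$, conjugated by $F_j$, fit together to a diffeomorphism $\Omega\to S$. It sends $\Omega\cap X_j$ onto $S\cap X_j$ and is the identity elsewhere. This proves part (1) of the Main Theorem.

\section{Existence and completeness of the Bergman metric}\label{bergman}

We use the following result of Chen \cite{Chen}.

\begin{theorem}\label{thm:chen}
Suppose that a complex manifold $X$ has a smooth strictly plurisubharmonic function $u:X\to[-1,0)$ such that $\{u<-\delta\}\Subset X$ for all $\delta>0$. Then $X$ has a complete Bergman metric.
\end{theorem}

Under the Cayley transform, $4r_0/|t+i|^2$ becomes the function $1-|\cdot|^2$ on the unit ball. So $\Phi_1$ is a strictly plurisubharmonic exhaustion of $S$, and
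\begin{equation}\label{Phi1}
\tfrac14\dd(-\log r_0)=\dd\Phi_1\geq4|\partial\Phi_1|^2 .
\end{equation}
By \eqref{selfr}, the function $\Phi_2:=-\frac13\log r$ is strictly plurisubharmonic on $\Omega$ and satisfies $\dd\Phi_2\geq\frac32|\partial\Phi_2|^2$.

Let $\widetilde\max$ be a regularized maximum \cite[Chapter I, 5.18]{Dem}. This is a smooth convex function on $\R^2$ whose partial derivatives are nonnegative and add up to $1$. It majorizes $\max$ and equals $\max$ when its arguments differ by at least $1$. Put
\[
\Xi:=\Phi_2\ \text{ on }\Omega\cap\bigcup_jX_j,\qquad\Xi:=\widetilde\max(\Phi_1,\Phi_2)\ \text{ on }\Omega\setminus\bigcup_jX_j .
\]
A point of $\Omega\cap\partial X_j$ lies in $F_j(S\cap\partial\mathcal Z)$, and $r=r_0$ near it. By (c), both formulas give $\Phi_2$ near such a point. So $\Xi$ is smooth and strictly plurisubharmonic. At each point $\partial\Xi$ is a convex combination of the $\partial\Phi_i$, and $\dd\Xi$ dominates the same combination of the $\dd\Phi_i$. Therefore $\dd\Xi\geq\frac32|\partial\Xi|^2$.

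The function $\Xi$ exhausts $\Omega$. Indeed, a sublevel set of $\Xi$ meets only finitely many $X_j$, and $r$ is bounded away from zero on it. Its part outside $\bigcup X_j$ lies in a sublevel set of $\Phi_1$, which is compact in $S$.

It follows that $-e^{-\Xi}$ is a smooth bounded exhaustion function with
\[
\dd(-e^{-\Xi})=e^{-\Xi}\big(\dd\Xi-|\partial\Xi|^2\big)\geq\tfrac13e^{-\Xi}\dd\Xi>0 .
\]
This proves part (2), and Theorem \ref{thm:chen} gives part (3).

\section{Kobayashi completeness}\label{kobayashi}

By part (2) and Sibony's theorem \cite{Sib81} recalled in the introduction, $\Omega$ is Kobayashi hyperbolic. For completeness we use, as in \cite{SZ}, a criterion of Nikolov and Pflug \cite[Proposition 3.6]{NP}.

\begin{theorem}\label{thm:np}
Let $D\subset\C^n$ be a domain in which no Kobayashi--Cauchy sequence tends to $\infty$. If each finite boundary point of $D$ has a neighborhood $O$ such that $D\cap O$ is Kobayashi complete, then $D$ is Kobayashi complete.
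\end{theorem}

The local condition holds for $\Omega$, since a strictly pseudoconvex domain is locally biholomorphic to a bounded convex one. To treat $\infty$, we compare the Kobayashi--Royden metrics $\kappa_\Omega$ and $\kappa_S$ by the method of \cite{Sib81}. Recall that $\kappa_S$ is the length function of $g_S:=\dd(-\log r_0)$.

\begin{claim}\label{sibony}
There is $c_0>0$ such that $\kappa_\Omega(p,\cdot)\geq c_0\kappa_S(p,\cdot)$ whenever the closed $g_S$-ball of radius $1$ about $p\in S$ misses all the sets $X_j$.
\end{claim}

\begin{proof}
Let $\Psi$ be a biholomorphism of $S$ onto the unit ball with $\Psi(p)=0$. The ball in the statement is $\{|\Psi|\leq\tanh1\}$. On it $r=r_0\geq e^{-2}r(p)$, because $|\partial\log r_0|^2\leq g_S$. By \eqref{selfr}, the negative function $v:=-(r/r(p))^{1/3}$ satisfies $\dd v\geq\frac19|v|\,\dd(-\log r)$ on $\Omega$. So $\dd v\geq g_S/20$ on our ball.

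Fix a smooth function $\chi\geq0$ which is supported in $\{|\cdot|<1/2\}$ and equals $1$ near $0$. For a constant $C$ independent of $p$, the function $u:=\chi(\Psi)\log|\Psi|+Cv$ is negative and plurisubharmonic on $\Omega$, the first term being extended by zero. If $f$ is a holomorphic map of the unit disc to $\Omega$ with $f(0)=p$, then $u(f(x))\leq\log|x|$ by the Schwarz lemma for subharmonic functions. Letting $x\to0$ gives $\kappa_S(p,f'(0))=|(\Psi\circ f)'(0)|\leq e^C$. So we can take $c_0=e^{-C}$.
\end{proof}

A path in $\Omega$ from $\{|\cdot|\leq R_j\}$ to $\{|\cdot|\geq R_j'\}$ contains an arc which crosses the shell $\{R_j\leq|\cdot|\leq R_j'\}$ and stays in it. This shell misses all the $X_i$, so the arc lies in $S$. By (a), Claim \ref{sibony} applies at the points of the arc whose $g_S$-distance from $S\cap\{|\cdot|\leq R_j\}$ lies in $(1,2)$, and these points account for $g_S$-length at least $1$. Hence the path has $\kappa_\Omega$-length at least $c_0$. Since this holds for all $j$ and $R_j\to\infty$, no Cauchy sequence tends to $\infty$. Part (4) follows from Theorem \ref{thm:np}.

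\section{Existence of a negatively pinched K\"ahler metric}\label{curvature}

In this section $m\geq2$. Let $\beta$ be a weight, let $\alpha$ be a smooth real function on $\HH$, and put $\varphi=\varphi_0+\beta$, $\gamma=\dd\varphi$ and $g=\dd(\varphi_0+\alpha)$. On $\Omega_\beta$ consider the potential
\[
\Phi:=\alpha-\log r_\beta=\varphi_0+\alpha-\log(1-|w|^2e^\varphi).
\]

\begin{proposition}\label{prop:curv}
For every $\Lambda\geq2$ there are $A\geq1$, $\eta\in(0,\frac13]$ and $0<\kappa_1\leq\kappa_2$, depending only on $m$ and $\Lambda$, with the following property. If {\rm(I)} or {\rm(II)} holds at each point of $\HH$, then $\dd\Phi$ is a K\"ahler metric on $\Omega_\beta$ with real sectional curvature in $[-\kappa_2,-\kappa_1]$.
\end{proposition}

\begin{proof}
We take $A\geq\Lambda$. Then either condition implies
\begin{equation}\label{basic}
\tfrac12g_0\leq g\leq2Ag_0,\qquad\Lambda^{-1}g_0\leq\gamma\leq2g .
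\end{equation}
In particular $\dd\Phi=g+\dd\varphi_1$ is positive. By continuity it is enough to estimate the curvature at a point $(p,w)$ with $w\neq0$.

\smallskip
\emph{The curvature tensor.} Put $x:=\log|w|^2+\varphi<0$, so that $\varphi_1=-\log(1-e^x)$. The first two derivatives of $\varphi_1$ with respect to $x$ are
\[
\tau:=\frac{e^x}{1-e^x}\in(0,\infty),\qquad Q:=\tau(1+\tau).
\]
Primes will denote derivatives in $\tau$; thus $Q'=1+2\tau$ and $Q'^2=1+4Q$. Let $\hat g:=g+\tau\gamma$, where $\tau$ is frozen at the given point. This is a K\"ahler metric on $\HH$, with connection $\hat\nabla$ and curvature $\hat R$.

As the fiber coordinate, with index $0$, we use $\zeta_0=\log w+\pi(\zeta)$. Here the holomorphic polynomial $\pi$ is chosen so that $x=2\Re\zeta_0+\varphi-2\Re\pi$ satisfies $x_i=x_{ik}=0$ at $p$. Latin indices run from $1$ to $m$. At our point the metric is then $\hat g\oplus Q$, and
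\begin{gather*}
\Phi_{ik\bar j}=\partial_k\hat g_{i\bar j},\qquad\Phi_{i0\bar j}=Q\gamma_{i\bar j},\qquad\Phi_{00\bar0}=QQ',\\
\Phi_{i\bar jk\bar l}=\partial_k\partial_{\bar l}\hat g_{i\bar j}+Q(\gamma_{i\bar j}\gamma_{k\bar l}+\gamma_{i\bar l}\gamma_{k\bar j}),\qquad\Phi_{i\bar jk\bar0}=Q\,\partial_k\gamma_{i\bar j},\\
\Phi_{i\bar j0\bar0}=QQ'\gamma_{i\bar j},\qquad\Phi_{0\bar00\bar0}=Q(QQ')' .
\end{gather*}
Up to symmetry and conjugation, all other derivatives of types $(2,1)$ and $(2,2)$ vanish. We insert these values into $R_{a\bar bc\bar d}=-\Phi_{a\bar bc\bar d}+\Phi^{e\bar f}\Phi_{ac\bar f}\Phi_{e\bar b\bar d}$, where, in this formula only, the indices run from $0$ to $m$. Letting the index $0$ refer from now on to the unit vector $Q^{-1/2}\partial/\partial\zeta_0$, we obtain
\begin{gather*}
R_{i\bar jk\bar l}=\hat R_{i\bar jk\bar l}-Q(\gamma_{i\bar j}\gamma_{k\bar l}+\gamma_{i\bar l}\gamma_{k\bar j}),\qquad R_{i\bar jk\bar0}=-\sqrt Q\,\hat\nabla_k\gamma_{i\bar j},\\
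R_{i\bar j0\bar0}=-M_{i\bar j},\qquad R_{0\bar00\bar0}=-2,\qquad R_{i\bar0k\bar0}=R_{i\bar00\bar0}=0,
\end{gather*}
where $M:=Q'\gamma-Q\,\gamma\hat g^{-1}\gamma$.

Let $u,v$ be the complex components of an orthonormal basis of a real two-plane. Up to a fixed positive factor, its sectional curvature is the contraction $R(B,B)$ of $R$ with two copies of the Hermitian matrix $B:=i(u\otimes\bar v-v\otimes\bar u)$. The squared norm of $B$ in the metric $\dd\Phi$ lies between $2$ and $4$. Denote the blocks of $B$ by
\[
H^{i\bar j}:=B^{i\bar j},\qquad\xi^i:=B^{i\bar0},\qquad a:=B^{0\bar0}.
\]
The matrix $H$ has the same form as $B$, so it has at most one positive and at most one negative eigenvalue. Write $\gamma\cdot H:=\gamma_{i\bar j}H^{i\bar j}$ and $\mathcal N_\gamma:=(\gamma\cdot H)^2+|H|_\gamma^2$. Norms without a subscript refer to $g_0$. Then
\begin{equation}\label{F}
\begin{split}
-R(B,B)={}&-\hat R(H,H)+Q\mathcal N_\gamma+2a\,M\cdot H+2a^2\\
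&+2M(\xi,\bar\xi)+4\sqrt Q\,\Re\big(\hat\nabla_k\gamma_{i\bar j}H^{i\bar j}\xi^k\big).
\end{split}
\end{equation}

\smallskip
\emph{The mixed terms.} By \eqref{basic}, the eigenvalues $\mu_i$ of $\gamma$ relative to $g$ lie in $[(2A\Lambda)^{-1},2]$. The eigenvalues of $M/Q'$ relative to $\gamma$ are
\[
1-\frac Q{Q'}\cdot\frac{\mu_i}{1+\tau\mu_i}.
\]
They are at least $1/2$, since this amounts to $\tau\mu_i\leq1+2\tau$. As $Q/Q'\geq\tau/2$, they are at most $1-\delta/2$, where $\delta:=\tau/(2\Lambda(A+\tau))$.

Write $H=x_1\,e_1\otimes\bar e_1-x_2\,e_2\otimes\bar e_2$ with $x_1,x_2\geq0$ and $e_1,e_2$ orthonormal for $\gamma$. Then $\mathcal N_\gamma=2(x_1^2-x_1x_2+x_2^2)$. The numbers $d_i:=M(e_i,\bar e_i)/Q'$ lie in $[\frac12,1-\frac\delta2]$, so their maximum $d$ satisfies $2d_1d_2\geq d\geq d^2$. Hence
\[
\frac{(M\cdot H)^2}{Q'^2}=(d_1x_1-d_2x_2)^2\leq d^2(x_1^2-x_1x_2+x_2^2)\leq\frac12\Big(1-\frac\delta2\Big)\mathcal N_\gamma .
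\]
Using $Q'^2=1+4Q$, $Q\geq\tau^2$ and $\mathcal N_\gamma\geq\Lambda^{-2}|H|^2$, we deduce that
\[
Q\mathcal N_\gamma-\frac12(M\cdot H)^2\geq\Big(\frac{Q\delta}2-\frac14\Big)\mathcal N_\gamma\geq\frac{c_1\tau^3}{A+\tau}|H|^2-\frac14\mathcal N_\gamma,\qquad c_1:=\frac1{4\Lambda^3}.
\]
Further, $2M(\xi,\bar\xi)\geq Q'|\xi|^2/\Lambda$. Since $Q/Q'\leq\tau$, the modulus of the last term in \eqref{F} is at most $Q'|\xi|^2/(2\Lambda)+8\Lambda\tau|\hat\nabla\gamma|^2|H|^2$. Completing the square in $a$, we arrive at
\begin{equation}\label{F2}
-R(B,B)\geq\mathcal E+\frac{c_1\tau^3}{A+\tau}|H|^2+\frac{Q'}{2\Lambda}|\xi|^2+2\Big(a+\frac{M\cdot H}2\Big)^2,
\end{equation}
where
\[
\mathcal E:=-\hat R(H,H)-\tfrac14\mathcal N_\gamma-8\Lambda\tau|\hat\nabla\gamma|^2|H|^2 .
\]

\smallskip
\emph{The horizontal term.} The curvature $R^0$ of $g_0$ satisfies $-R^0(H,H)=\mathcal N_{g_0}\geq|H|^2$. Suppose that $\hat g=sg_0+P$ with a constant $s>0$, and that $\hat g\geq s'g_0$ at $p$ with $s'>0$. The formulas for the curvature and the Christoffel symbols in $g_0$-normal holomorphic coordinates give, at $p$,
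\begin{equation}\label{comp}
|\hat R-sR^0|\leq C\Big(\|P\|_p+\frac{\|P\|_p^2}{s'}\Big),\qquad|\hat\nabla\gamma|\leq|\nabla\gamma|+C\frac{\|P\|_p|\gamma|}{s'},
\end{equation}
with $C=C(m)$.

\medskip\noindent
{\bf Case 1.} {\it Condition {\rm(I)} holds at $p$.}

\smallskip
Take $s=A_p+\tau\geq1+\tau$ and $s'=s/2$. Then $\|P\|_p\leq\eta(1+\tau)$, and \eqref{comp} gives $|\hat R-sR^0|\leq C\eta(1+\tau)$ and $|\hat\nabla\gamma|\leq C\eta$. For small $\eta$ we also have $\mathcal N_\gamma\leq2\mathcal N_{g_0}$. So we can fix $\eta=\eta(m,\Lambda)$ such that
\[
\mathcal E\geq\big(\tfrac12+\tau\big)\mathcal N_{g_0}-C\Lambda\eta(1+\tau)|H|^2\geq\tfrac14(1+\tau)|H|^2 .
\]

\medskip\noindent
{\bf Case 2.} {\it Condition {\rm(II)} holds at $p$.}

\smallskip
Take $s=A$, $P=\tau\gamma$ and $s'=\tau/\Lambda$. Now \eqref{comp} gives $|\hat R-AR^0|\leq C\tau$ and $|\hat\nabla\gamma|\leq C$ with $C=C(m,\Lambda)$. Therefore
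\[
\mathcal E\geq\big(A-C_2(1+\tau)\big)|H|^2,
\]
where $C_2$ depends on $m$ and $\Lambda$ but not on $A$. We fix $A\geq4C_2$ so large that
\[
C_2(1+\tau)\leq\frac12\Big(A+\frac{c_1\tau^3}{A+\tau}\Big)\qquad\text{for all }\tau>0 .
\]
For $\tau\leq A/(4C_2)$ this holds because the left side is at most $A/2$. For $\tau>A/(4C_2)$ we have $\tau^3/(A+\tau)\geq\tau^2/(1+4C_2)$, and the inequality holds once $A$, and with it $\tau$, is large.

\medskip
From now on the constants may depend on $m$, $\Lambda$ and $A$. In both cases the first two terms on the right of \eqref{F2} add up to at least $C^{-1}(1+\tau)^2|H|^2$. Since $|M|\leq C(1+\tau)$, it follows that
\[
-R(B,B)\geq C^{-1}\big((1+\tau)^2|H|^2+(1+\tau)|\xi|^2+a^2\big).
\]
The reverse inequality, with $C$ in place of $C^{-1}$, follows term by term from \eqref{F}, because $|\hat R|\leq C(1+\tau)$ and $|\hat\nabla\gamma|\leq C$. Finally, $\hat g$ is comparable to $(1+\tau)g_0$. So the expression in parentheses is comparable to the squared norm of $B$ in the metric $\dd\Phi$, and hence to $1$.
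\end{proof}

We return to $\Omega$, with $n\geq3$. The functions $\alpha_{N_j}\circ F_j^{-1}$ on $\Omega\cap O_j$ fit together to a smooth function $\alpha$ on $\Omega$ which vanishes outside $\bigcup X_j$. Put
\[
\omega:=\dd(\alpha-\log r).
\]
On $\Omega\cap O_j$ the map $F_j$ identifies $\omega$ with a metric covered by Proposition \ref{prop:curv}. The constants there do not depend on $j$, so the sectional curvature of $\omega$ lies in $[-\kappa_2,-\kappa_1]$ on the whole of $\Omega$.

In each of these charts $\omega\geq\frac12\dd\varphi_0+\dd\varphi_1$. Thus, by \eqref{self}, $\Phi_2$ has bounded gradient with respect to $\omega$. Outside $\bigcup X_j$ we have $\omega=g_S$, and there $\Phi_1$ has bounded gradient by \eqref{Phi1}. Hence the exhaustion function $\Xi$ has bounded gradient, and $\omega$ is complete.

Since $\Omega$ is simply connected, the rest of part (5) follows from a theorem of Wu and Yau \cite[Corollary 7]{WY}.

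\begin{theorem}
On a simply connected complete K\"ahler manifold with sectional curvature between two negative constants, the Bergman metric, the Kobayashi--Royden metric and the complete K\"ahler--Einstein metric of negative curvature exist and are uniformly equivalent to the given metric.
\end{theorem}

\section{Nonexistence of nonconstant bounded holomorphic functions}\label{liouville}

Let $f$ be holomorphic on $\Omega$ with $|f|\leq1$. For each $j$, the function $f\circ F_j$ is defined on $\Omega_{\beta_{N_j}}$. The fiber of this domain over $\zeta\in\HH$ is the disc of radius $\exp(-\frac12(\varphi_0+\beta_{N_j})(\zeta))$. By Cauchy's inequality, the holomorphic function
\[
h_j(\zeta):=\frac{\partial(f\circ F_j)}{\partial w}(\zeta,0)
\]
satisfies $|h_j|^2\leq\exp(\varphi_0+\beta_{N_j})$ on $\HH$. The choice (d) in Section \ref{domain} and \eqref{Z} now give
\[
|(Z_{k_j}f)(p_j)|\leq1/j .
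\]
For each $k$, every point of $S$ is a limit of points $p_j$ with $k_j=k$ and $j\to\infty$. Therefore
\[
\frac{\partial f}{\partial z_k}+2i\bar z_k\frac{\partial f}{\partial t}=0\quad\text{on }S,\qquad k=1,\dots,m .
\]
Applying $\partial/\partial\bar z_k$, we get $\partial f/\partial t=0$, and then $\partial f/\partial z_k=0$ for all $k$. So $f$ is constant on $S$, and by the identity theorem on $\Omega$. This proves part (6) and finishes the proof of the Main Theorem.

\begin{corollary}
For the domain $\Omega$ the following statements hold:
\begin{enumerate}
\item Its Carath\'eodory pseudometric vanishes identically.
\item Every holomorphic map from $\Omega$ to a manifold covered by a bounded domain is constant. In particular, a nonconstant holomorphic function on $\Omega$ omits at most one value.
\item Every positive pluriharmonic function on $\Omega$ is constant.
\end{enumerate}
\end{corollary}

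\begin{proof}
The first statement is immediate from part (6). As $\Omega$ is simply connected, a map as in the second statement lifts to the bounded domain; this applies to $\C$ minus two points. For the same reason a positive pluriharmonic function is the real part of a holomorphic function $f$, and then $e^{-f}$ is bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} Z. B\l ocki and P. Pflug, \emph{Hyperconvexity and Bergman completeness}, Nagoya Math. J. \textbf{151} (1998), 221--225.

\bibitem{Cal} E. Calabi, \emph{M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 269--294.

\bibitem{Chen} B.-Y. Chen, \emph{Bergman completeness of hyperconvex manifolds}, Nagoya Math. J. \textbf{175} (2004), 165--170.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem{GW} R. E. Greene and H. Wu, \emph{Function theory on manifolds which possess a pole}, Lecture Notes in Math. 699, Springer, 1979.

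\bibitem{HST} T. Harz, N. Shcherbina and G. Tomassini, \emph{On defining functions for unbounded pseudoconvex domains}, arXiv:1405.2250.

\bibitem{Her} G. Herbort, \emph{The Bergman metric on hyperconvex domains}, Math. Z. \textbf{232} (1999), 183--196.

\bibitem{HS} A. D. Hwang and M. A. Singer, \emph{A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. \textbf{354} (2002), 2285--2325.

\bibitem{NP} N. Nikolov and P. Pflug, \emph{Local vs. global hyperconvexity, tautness or $k$-completeness for unbounded open sets in $\C^n$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{4} (2005), 601--618.

\bibitem{O1} OpenAI, \emph{A negatively pinched K\"ahler threefold without bounded holomorphic coordinates}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{One-sided negative sectional curvature and the holomorphic Liouville property}, preprint, September 2026, github.com/openai/math.

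\bibitem{RW} J. Ryll and P. Wojtaszczyk, \emph{On homogeneous polynomials on a complex ball}, Trans. Amer. Math. Soc. \textbf{276} (1983), 107--116.

\bibitem{SZ} N. Shcherbina and L. Zhang, \emph{A Kobayashi and Bergman complete domain without bounded representations}, arXiv:2003.06728.

\bibitem{Sib75} N. Sibony, \emph{Prolongement des fonctions holomorphes born\'ees et m\'etrique de Carath\'eodory}, Invent. Math. \textbf{29} (1975), 205--230.

\bibitem{Sib81} N. Sibony, \emph{A class of hyperbolic manifolds}, in: Recent developments in several complex variables, Ann. of Math. Stud. 100, Princeton Univ. Press, 1981, 357--372.

\bibitem{WY} D. Wu and S.-T. Yau, \emph{Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{33} (2020), 103--133.

\bibitem{Wu} H. Wu, \emph{Normal families of holomorphic mappings}, Acta Math. \textbf{119} (1967), 193--233.

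\bibitem{Yau} S.-T. Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

\end{thebibliography}

\end{document}
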